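# Infinitely many solutions of the Brezis–Nirenberg problem in dimensions 4, 5 and 6 without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N=4,5,6$ and every $\lambda>0$, we prove that the Brezis–Nirenberg problem has infinitely many sign-changing solutions, with unbounded energy, on every smooth bounded convex domain. For $N=4,5$ and every $\lambda>\lambda_1$, the same holds on every smooth bounded domain. No symmetry, nondegeneracy or nonresonance is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain with first Dirichlet eigenvalue $\lambda_1$. Put $p=\frac{N+2}{N-2}$, $2^*=p+1$ and $f(u)=|u|^{p-1}u$. The solutions of the Brezis–Nirenberg problem
$$-\Delta u=\lambda u+f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega\tag{1.1}$$
are the critical points of $J(u)=\frac12\int(|\nabla u|^2-\lambda u^2)-\frac1{2^*}\int|u|^{2^*}$.

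### Previous results

For $N\ge4$ a nontrivial solution exists for every $\lambda>0$. This goes back to [BN, CFP], and the last resonant cases for $N=4$ were settled by He, Liu, Wei and Wu [HLWW]. For $N\ge7$, Devillanova and Solimini [DS1] found infinitely many solutions, and Schechter and Zou [SZ] found infinitely many sign-changing ones. Both use a compactness theorem that fails for $N\le6$.

For $N=4,5,6$ and domains without symmetry, only finitely many solutions were known for a given $\lambda$.

- Extending [DS2], Clapp and Weth [CW] obtained at least $\frac{N+1}2$ pairs if $\lambda$ is not an eigenvalue, and $\frac{N+2}2$ pairs if $\lambda<\lambda_1$. See [CSZ] for eigenvalues.
- Cerami, Fortunato and Struwe [CFS] obtained one pair for each eigenvalue in an interval of fixed length above $\lambda$.
- Bubbling constructions such as [IV, PV, LVWW1, LVWW2, PRV] fix the number of bubbles and let $\lambda$ tend to a special value.

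Infinitely many solutions were known in symmetric domains [FJ], including the three-dimensional ball [SWY].

Li, Vaira, Wei and Wu [LVWW2, Open question 2] ask whether a general bounded domain, convex if necessary, carries infinitely many sign-changing solutions of arbitrarily large energy for every $\lambda>0$. Their Open question 4 asks for infinitely many sign-changing solutions in general domains when $N\le6$.

### New results

Put $L(y,y')=|y-y'|$ and consider the following condition.

**(C)** There is a nonempty compact set $\mathcal K\subset\partial\Omega\times\partial\Omega$, with a neighbourhood $\mathcal O$, such that $L\equiv L_0>0$ on $\mathcal K$, $L-L_0$ has one strict sign on $\mathcal O\setminus\mathcal K$, and the open segment from $y$ to $y'$ lies in $\Omega$ for all $(y,y')\in\mathcal K$.

Every convex domain satisfies (C): take the pairs realizing the diameter. So does every domain with disconnected boundary: take the closest pairs of points lying in different boundary components.

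Let $\beta$ be the energy of the standard bubble in $\mathbb R^N$.

**Theorem 1.** *Let $N\in\{4,5,6\}$, and let $\Omega$ be convex or, more generally, satisfy (C). For every $\lambda>0$ and every sufficiently large integer $k$, problem (1.1) has a sign-changing solution $u_k$, and $J(u_k)/k\to\beta$.*

**Theorem 2.** *Let $N\in\{4,5\}$. The same conclusion holds for every smooth bounded domain and every $\lambda>\lambda_1$.*

Theorem 1 settles Open question 2, in its convex form, in dimensions 4, 5 and 6. Theorem 2 settles Open question 4 for $N=4,5$ and $\lambda>\lambda_1$. We do not treat $N=3$, nor domains violating (C) when $N=6$ or $\lambda\le\lambda_1$.

### Method

The starting point is the idea of Pistoia and Vaira [PV] that, for $\lambda$ away from zero, a bubble can be held in equilibrium by a background of opposite sign. In dimension 6, the background must have a critical point of height exactly $\lambda/2$ at the centre of the bubble. (See [IV] for $N=4,5$.) In [PV] the background is a given solution, so this condition singles out special values of $\lambda$.

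We let the other bubbles create the background, so that it adjusts itself to any $\lambda$. As in Wei and Yan [WY], the large parameter is the number of bubbles.

For Theorem 1, bubbles of alternating sign line up along a chord orthogonal to the boundary. Related patterns appear in [BDP, AMW]. For Theorem 2, positive bubbles spread according to an equilibrium measure of the Green function of $-\Delta-\lambda$, whose potential is negative on its support.

**Notation.** Set $n=N-2$ and $m=n/2$, and note that $p\ge2$. We write $\rho(x)=\operatorname{dist}(x,\partial\Omega)$, $|\cdot|_s$ for the $L^s$ norm, and $\|u\|=|\nabla u|_2$. Constants never depend on $k$. Auxiliary letters are local to each section.

## 2. Green function and self-energy

Let $E=\ker(-\Delta-\lambda)\subset H^1_0(\Omega)$, possibly trivial, and let $\Pi$ be the $L^2$ projection onto $E$. Let $\mathcal G$ be the inverse of $-\Delta-\lambda$ on $E^\perp$, extended by zero on $E$, and let $G$ be its kernel. Let $\mathcal G_0$ and $G_0$ be the Dirichlet Green operator and Green function of $-\Delta$.

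Let $\Gamma=\gamma|x|^{-n}$ be the fundamental solution of $-\Delta$. The Bessel series gives a real radial fundamental solution $\Gamma_\lambda$ of $-\Delta-\lambda$ such that, on bounded sets,
$$\Gamma_\lambda=\Gamma+\lambda\Gamma_2+O\big(|x|^{6-N}(1+|\log|x||)\big),\qquad|\nabla(\Gamma_\lambda-\Gamma)|\lesssim|x|^{1-n}.\tag{2.1}$$
Here $\Gamma_2=\frac{\gamma}{2(N-4)}|x|^{4-N}$ for $N=5,6$, and $\Gamma_2=\frac\gamma2\log\frac1{|x|}$ for $N=4$. Put $H(x,y)=\Gamma_\lambda(x-y)-G(x,y)$.

**Lemma 2.1.**

(G1) *$G$ is the sum of a nonnegative kernel and a $C^1$ kernel on $\overline\Omega\times\overline\Omega$ that vanishes on the boundary. Moreover, $-C\rho(x)\le G(x,y)\le C|x-y|^{-n}$.*

(G2) *$H$ is symmetric and smooth in $\Omega\times\Omega$, and*
$$|\nabla_x^a\nabla_y^bH|\lesssim\rho(x)^{-a}\rho(y)^{-b}\big(\rho(x)+\rho(y)+|x-y|\big)^{-n}.$$

(G3) *As $\ell\to0$, uniformly in $y\in\partial\Omega$, we have $\ell^nH(y+\ell x,y+\ell x')\to\Gamma(x-\bar x')$ in $C^1_{loc}$, for $x,x'$ in the inner tangent half-space at $y$. Here $\bar x'$ is the reflection of $x'$ in the tangent hyperplane.*

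*Proof.* Write $\mathcal G=\sum_{j=1}^l\lambda^{j-1}\mathcal G_0^j+\mathcal R_l$. The operator $\mathcal R_l$ multiplies the $i$-th Dirichlet eigenfunction by $O(\lambda_i^{-l})$. For large $l$ its kernel is therefore $C^1$ up to the boundary and vanishes there. The kernels of $\mathcal G_0^j$ are nonnegative, and are $O(|x-y|^{1-n})$ for $j\ge2$. This gives (G1) and $|G-G_0|\lesssim|x-y|^{1-n}$.

The bound $|H|\lesssim|x-y|^{-n}$ gives (G2) with $a=b=0$ when $|x-y|\ge c\rho(y)$. In the small ball $B(y,c\rho(y))$, apply the maximum principle to $(-\Delta_x-\lambda)H=\Pi(x,y)$. Interior estimates in each variable then bound the derivatives.

Finally, $G_0$ lies between the Green functions of an interior tangent ball and of the complement of an exterior tangent ball. This identifies the limit in (G3), and (G2) gives $C^1_{loc}$ convergence. ∎

The bubbles $U=U_{\delta,\xi}=(Nn)^{n/4}\delta^m(\delta^2+|x-\xi|^2)^{-m}$ solve $-\Delta U=U^p$, and $\int U^{2^*}=N\beta$. We use their nondegeneracy [BE]: the kernel of $-\Delta-pU^{p-1}$ in $D^{1,2}(\mathbb R^N)$ is spanned by $\delta\partial_\delta U$ and the $\delta\partial_{\xi^l}U$.

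We parametrize the scale by the charge $q=\int U^p$, a constant multiple of $\delta^m$. By scaling, there are $b_1,b_2>0$ such that
$$s(q):=\frac\lambda2\iint\Gamma_2(x-y)U^p(x)U^p(y)=\begin{cases}b_1q^{p-1},&N=5,6,\\ b_1q^2\log(b_2/q),&N=4.\end{cases}$$
The function $s'(q)/q$ is strictly decreasing and tends to $\infty$ as $q\to0$.

## 3. A reduction uniform in the number of bubbles

For each $k$, fix a small radius $r$ and signs $\sigma_1,\dots,\sigma_k$. Consider bubbles $U_i=U_{\delta_i,\xi_i}$ with charges $q_i$, and $e\in E$. Assume that, for some $\delta>0$ and $\tau\ge0$,
$$\delta_i\asymp\delta,\qquad|\xi_i-\xi_j|\ge4r\ (i\neq j),\qquad\rho(\xi_i)\ge4r,\qquad|e|_\infty\le\tau\lesssim\delta^mr^{-n}.\tag{3.1}$$

Let $\varepsilon=\delta/r<1/2$ and $B_i=B(\xi_i,r)$. Let $\chi_i=\chi((x-\xi_i)/r)$, where $\chi$ is a radial cutoff equal to 1 on $B(0,\frac14)$ and supported in $B(0,\frac12)$. Define
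$$S_i=\chi_iU_i^p,\quad S=\sum\sigma_iS_i,\quad W=\mathcal GS+e,\quad V=\sum\sigma_i1_{B_i}U_i,\quad Y=W-V.$$
Thus $W$ is the approximate solution and $Y$ is its background. Errors are measured by
$$w=\delta^m\sum_j(r+|x-\xi_j|)^{-n}+\delta^{2-m}|\log\delta|\,1_{\cup B_i},\qquad\eta=\big||V|^{p-1}w+w^p+\tau^p\big|_{\frac{2N}{N+2}}.$$
The model energy is
$$M=-\frac12\sum_{i\ne j}\sigma_i\sigma_jq_iq_jG(\xi_i,\xi_j)+\frac12\sum_iq_i^2H(\xi_i,\xi_i)-\sum_is(q_i)-\sum_i\sigma_iq_ie(\xi_i).$$
With $\hat Y_i=\sum_{j\ne i}\sigma_jq_jG(\cdot,\xi_j)-\sigma_iq_iH(\cdot,\xi_i)+e$, we have
$$\partial_{q_i}M=-\sigma_i\hat Y_i(\xi_i)-s'(q_i),\qquad\nabla_{\xi_i}M=-\sigma_iq_i\nabla\hat Y_i(\xi_i).\tag{3.2}$$
For $N=6$ we have $s'=\lambda/2$, so the vanishing of (3.2) is exactly the condition of [PV].

Let $D$ denote any directional derivative
$$D=\sum_i(\theta_iq_i\partial_{q_i}+rv_i\cdot\nabla_{\xi_i})+\dot e\cdot\partial_e,\qquad|\theta_i|,|v_i|\le1,\quad|\dot e|_\infty\le\tau.$$
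Set $g=r/(\delta+|x-\xi_i|)$ on $B_i$ and $g=1$ elsewhere. If all $v_i$ vanish, set $g\equiv1$.

**Proposition 3.1.** *Consider a family of configurations satisfying (3.1), on which $k\varepsilon^2|\log\varepsilon|+|w|_{2^*}+\tau+\eta\to0$ uniformly as $k\to\infty$. For large $k$ there is $\phi\in H_0^1(\Omega)$, of class $C^1$ in $(q,\xi,e)$, with $\|\phi\|\lesssim\eta$, such that $u=W+\phi$ and $F=J(u)$ have the following properties.*

(a) *At a critical point of $F$, $u$ solves (1.1). At every point, $\partial_eF[\dot e]=-\int f(u)\dot e$.*

(b) $F=k\beta+M-\frac1{2^*}\int|Y|^{2^*}+O\big(\eta^2+|\log\delta|\int|V|^{p-1}w^2+\int|V|w^p\big)$.

(c) $|D(F-M)|\lesssim|g|_\infty\eta^2+\eta(|w|_{2^*}+|\dot e|_\infty)+|\log\delta|\int g|V|^{p-1}w^2$.

*Proof.* **Step 1: pointwise bounds.** When differentiating $V$ and $Y$ we keep the balls fixed. By Lemma 2.1, outside $B_j$,
$$|\mathcal GS_j|+|D\mathcal GS_j|\lesssim\delta^m(r+|x-\xi_j|)^{-n}.$$
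On $B_i$ write $Y=\sigma_iY_i^0+Y_i^1$, where
$$Y^0_i=(\Gamma_\lambda-\Gamma)*S_i-\Gamma*((1-\chi_i)U_i^p),\qquad Y_i^1=\sum_{j\ne i}\sigma_j\mathcal GS_j-\sigma_i\int H(\cdot,y)S_i(y)\,dy+e.$$
By (G2), $r^l|\nabla^lY_i^1|\lesssim w$ for $l\le3$.

The function $Y_i^0$ is radial about $\xi_i$. By (2.1), its first term is $O(\delta^{2-m}|\log\delta|)$ and has gradient $O(\delta^m(\delta+|x-\xi_i|)^{1-n})$. Its second term, and $D$ of that term, are $O(\varepsilon^2\delta^mr^{-n})$. Since $|q_i\partial_{q_i}S_i|\lesssim S_i$, we obtain
$$|Y-e|\lesssim w,\qquad|DY|\lesssim gw+|\dot e|,\qquad|DV|\lesssim g|V|.\tag{3.3}$$

On $B_i$, $w$ is comparable to a constant and $\tau\lesssim w$. Also $U_i\lesssim w$ where $\chi_i\ne1$. Put $P_i=p\chi_iU_i^{p-1}$, $P=\sum P_i$ and $R=f(W)-S$. Taylor's formula gives
$$|R|+g^{-1}|DR|\lesssim|V|^{p-1}w+w^p+\tau^p,\qquad|R-P_iY|\lesssim U_i^{p-2}w^2+w^p\ \text{ on }B_i.\tag{3.4}$$

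**Step 2: linear theory.** We use a Birman–Schwinger argument. Define $A:H_0^1(\Omega)\to\bigoplus_{i=1}^kL^2(\mathbb R^N)$ by $A\phi=(\sqrt{P_i}\phi)_i$. The blocks of $AA^*$ are $\sqrt{P_i}\,\mathcal G_0\sqrt{P_j}$. Let $T$ be the block diagonal operator with blocks $h\mapsto\sqrt{P_i}\,\Gamma*(\sqrt{P_i}h)$.

Each block of $AA^*-T$ has kernel $O(r^{-n}\sqrt{P_i(x)P_j(y)})$, and $\int P_i\lesssim r^n\varepsilon^2|\log\varepsilon|$. Hence
$$\|AA^*-T\|\lesssim k\varepsilon^2|\log\varepsilon|=o(1).$$

After rescaling, $\sqrt{P_i}\to(pU_{1,0}^{p-1})^{1/2}$ in $L^N$. By the Hardy–Littlewood–Sobolev inequality, the blocks of $T$ converge in norm, uniformly in $i$, to a single compact operator.

Let $Z_{il}$, $0\le l\le N$, be the functions $\delta_i\partial_{\delta_i}U_i$ and $\delta_i\partial_{\xi_i^l}U_i$. Let $\mathcal Z$ be the span of the mutually orthogonal vectors $\sqrt{P_i}Z_{il}$, each placed in the $i$-th summand. Nondegeneracy of the bubble gives
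$$\|(1-T)\zeta\|=o(\|\zeta\|)\ \text{ on }\mathcal Z,\qquad\|(1-T)h\|\ge c\|h\|\ \text{ on }\mathcal Z^\perp.\tag{3.5}$$
In particular, $A$ is bounded and $\|A^*\zeta\|=(1+o(1))\|\zeta\|$ on $\mathcal Z$.

Also $|A^*h|_1\lesssim(\int P)^{1/2}\|h\|$, so interpolation gives $|A^*h|_2=o(\|h\|)$. Thus $A\mathcal G_0=o(1)$ and $A|_E=o(1)$, and $A^*\mathcal Z$ is asymptotically orthogonal to $E$.

For every $\theta>0$ we have $|f'(W)-P|\le\theta P+C_\theta(w+\tau)^{p-1}$. Consequently
$$J''(W)=1-\lambda\mathcal G_0-A^*A+o(1),\qquad\int(|V|+w+\tau)^{p-1}\phi^2\lesssim\|\phi\|^2.\tag{3.6}$$

We claim that the compression of $J''(W)$ to $X=(E+A^*\mathcal Z)^\perp$ has a uniformly bounded inverse. It is self-adjoint, so otherwise there is a sequence of unit vectors $\phi\in X$ with
$$\phi-\lambda\mathcal G_0\phi-A^*A\phi=A^*\zeta+e^\sharp+o(1),$$
where $\zeta\in\mathcal Z$ and $e^\sharp\in E$ are bounded. Applying $A$ gives $(1-T)A\phi=\zeta+o(1)$. Pairing with $\zeta$ shows $\zeta=o(1)$, and then $A\phi=o(1)$ by (3.5). Hence $\phi-\lambda\mathcal G_0\phi=e^\sharp+o(1)$. Since $\phi\perp E$, this forces $\phi=o(1)$, a contradiction.

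**Step 3: the correction.** By (3.6) and Hölder's inequality, $\int|W|^{p-2}|\phi|\psi^2\lesssim\|\phi\|\|\psi\|^2$. Hence $\|J''(W+\phi)-J''(W)\|\lesssim\|\phi\|$ for $\|\phi\|\le1$. Moreover, $\nabla J(W)=-\mathcal G_0R$ modulo $E$, and $\|\mathcal G_0R\|\lesssim\eta$.

The contraction principle gives a unique $\phi$ in a fixed small ball of $X$ such that
$$\nabla J(W+\phi)=A^*\zeta+e^\sharp,\qquad\zeta=\sum c_{il}\sqrt{P_i}Z_{il},\quad e^\sharp\in E.$$
It satisfies $\|\phi\|+\|\zeta\|\lesssim\eta$ and $F=J(W)+O(\eta^2)$. It is $C^1$ by the implicit function theorem. Differentiating the orthogonality conditions gives, for any parameter derivative $\partial$,
$$J'(u)[\partial\phi]=-\sum c_{il}\int\partial(P_iZ_{il})\phi.\tag{3.7}$$
This vanishes for $\partial=\partial_e$, which gives the formula in (a).

At a critical point, choose the $(q,\xi)$-direction $\partial$ for which $\sigma_i\partial U_i=\sum_lc_{il}Z_{il}$. We have $\mathcal G-\mathcal G_0=(\lambda\mathcal G-\Pi)\mathcal G_0$, and derivatives of the cutoffs contribute $O(\sqrt k\,\varepsilon^{(N+4)/2}\|\zeta\|)$. Therefore $\partial W=A^*\zeta+o(\|\zeta\|)$, and $\partial W\perp E$. With (3.7), this yields $0=\partial F=(1+o(1))\|\zeta\|^2$. So $\zeta=0$, and $\partial_eF=0$ gives $e^\sharp=0$. This proves (a).

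Next, $J''(W)[\phi,DW]=-\int\phi\,DR=O(|g|_\infty\eta^2)$. The Taylor remainder in $J'(W+\phi)[DW]$ is at most
$$C|g|_\infty\int\big((|V|+w+\tau)^{p-1}\phi^2+|\phi|^{p+1}\big)\lesssim|g|_\infty\eta^2.$$
Since $|D(P_iZ_{il})|\lesssim gU_i^p$, Cauchy–Schwarz bounds (3.7) for $\partial=D$ by $C|g|_\infty\|\zeta\|(\int|V|^{p-1}\phi^2)^{1/2}$. Thus
$$DF=D(J(W))+O(|g|_\infty\eta^2).$$

**Step 4: expansion of $J(W)$.** Radial symmetry and Taylor's formula give
$$\int S_i\psi=q_i\psi(\xi_i)+O\Big(\delta^m\varepsilon^2|\log\delta|\sup_{B_i}(|\psi|+r^2|\nabla^2\psi|)\Big),\tag{3.8}$$
and the same holds with $q_i\partial_{q_i}S_i$ in place of $S_i$. In particular, $Y_i^1-\hat Y_i$ and $r\nabla(Y_i^1-\hat Y_i)$ are $O(\varepsilon^2|\log\delta|w)$ on $B_i$. By (2.1), with errors $O(\delta^2\varepsilon^2\log^2\delta)$,
$$\int S_iY_i^0=2s(q_i),\qquad\int(q_i\partial_{q_i}S_i)Y_i^0=q_is'(q_i).\tag{3.9}$$
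All the resulting errors for the $i$-th bubble are bounded by
$$C\delta^m\varepsilon^2|\log\delta|\,w(\xi_i)\lesssim|\log\delta|\int_{B_i}|V|^{p-1}w^2.$$

Now $J(W)=\frac12\int S(W-e)-\frac1{2^*}\int|W|^{2^*}$, and
$$|W|^{2^*}=|V|^{2^*}+2^*SY+|Y|^{2^*}+O(|V|^{p-1}w^2+|V|w^p).$$
The truncation errors in $\int SV$ and $\int|V|^{2^*}$ are $O(k\varepsilon^N)=O(\int|V|w^p)$. So, up to the errors allowed in (b),
$$J(W)=k\beta-\tfrac12\int S(Y-e)-\int Se-\tfrac1{2^*}\int|Y|^{2^*}.$$
Equations (3.8) and (3.9) now give (b).

Finally, $D(J(W))=-\int R\,DW-\int S\dot e$. By (3.3) and (3.4), this equals
$$-\int PY\,DV-\int S\dot e$$
up to the errors allowed in (c). Here we used $\int gw^{p+1}\lesssim\int w^{p+1}\le\eta|w|_{2^*}$.

The term $Y_i^0$ does not contribute to the $\xi_i$-derivative, by oddness. Against $Y_i^1$, replace $P_iDU_i$ by $DS_i$; the difference has $L^1$ norm $O(\delta^m\varepsilon^2)$. Integration by parts, (3.8), (3.9) and (3.2) then identify the expression with $DM$, within the allowed errors. This proves (c). ∎

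Every solution obtained in this way satisfies $|u-V|_{2^*}\to0$. Hence
$$J(u)=\tfrac1N\int|u|^{2^*}=k(\beta+o(1)).$$
It changes sign if both signs $\sigma_i$ occur. It also changes sign if $\lambda\ge\lambda_1$, as one sees by testing with the first eigenfunction. **It therefore remains only to find critical points of $F$.**

## 4. A critical point lemma

We use a version of Ważewski's retraction argument.

**Lemma 4.1.** *Let $X=X_1\times\dots\times X_l$ be a product of compact smooth manifolds with boundary, with outward vector fields $\mathbf n_j$. Let $Z$ be a nonempty compact subset of a manifold, and let $F$ be $C^1$ near $X\times Z$. Assume:*

1. *For each $j$, either $\mathbf n_jF>0$ on the face $\{x_j\in\partial X_j\}$, or $X_j$ is a ball and $\mathbf n_jF<0$ on that face.*
2. *For each $z\in\partial Z$ there is $z'\in Z$ such that every critical value of $F(\cdot,z')$ is smaller than every critical value of $F(\cdot,z)$.*

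*Then $F$ has a critical point in $X\times Z$. If there is no variable $z$, assumption 1 suffices.*

*Proof.* Suppose there is no critical point. Call the faces of the second kind exit faces, and let $\mathbb B$ be the product of the corresponding balls. Let $\Sigma=\{(x,z):z\in\partial Z,\ d_xF=0\}$.

If $\Sigma\ne\emptyset$, apply assumption 2 at a minimum point of $F|_\Sigma$. This gives $z'$ and a number $c<\min_\Sigma F$ exceeding all critical values of $F(\cdot,z')$. If $\Sigma=\emptyset$, take any $z'$ and any $c>\max F$.

A partition of unity gives a smooth vector field $v$ such that:

- $v$ points strictly outward on exit faces and strictly inward on the other faces;
- the $Z$-component of $v$ vanishes near $\partial Z$;
- $dF(v)\le0$, with strict inequality on $\{F\le c\}$.

Indeed, near a point of $\partial X\times Z$ use the sum of the appropriate $\pm\mathbf n_j$. Near $\Sigma$ use zero. Elsewhere use a descent direction, taken in the $x$ variables if $z\in\partial Z$.

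Similarly, there is a field $v'$ on $X\times\{z'\}$ with the same behaviour on the faces and with $dF(v')\le0$, strictly on $\{F\ge c\}$.

Flow by $v'$ for a long fixed time and then by $v$, stopping at the exit faces. After the first stage, every point has stopped or lies in $\{F\le c\}$. So every point stops in finite time. By transversality, the endpoint depends continuously on the starting point. Starting from a copy of $\mathbb B$ and projecting to $\mathbb B$, we obtain a retraction of $\mathbb B$ onto $\partial\mathbb B$, which is impossible. ∎

## 5. Alternating chains

In this section we prove Theorem 1 when $E=\{0\}$, when $N=6$, and when $\lambda=\lambda_1$. The remaining cases are contained in Theorem 2.

### 5.1 The chain between parallel walls

Let $\mathcal X$ be the space of $\zeta=(a_i,z_i)_{i=1}^k$, with $a_i\in\mathbb R$ and $z_i=(z_i^\parallel,z_i^\perp)\in\mathbb R\times\mathbb R^{N-1}$, such that
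$$\sum a_i=0,\qquad z_1^\perp=z_k^\perp=0.$$
Extend these sequences $2k$-periodically, with $a$ and $z^\perp$ even and $z^\parallel$ odd under $i\mapsto1-i$. Put
$$\|\zeta\|^2=\sum_{i=1}^{2k}(a_i^2+|z_{i+1}-z_i|^2),\qquad x_i=(i-\tfrac12)\iota+z_i,\qquad\iota=(1,0,\dots,0).$$
With $d_i=\min(i,k+1-i)$, Cauchy–Schwarz and the discrete Hardy inequality give
$$|z_i|\lesssim\sqrt{d_i}\,\|\zeta\|,\qquad\sum_{i=1}^k|z_i|^2/d_i^2\lesssim\|\zeta\|^2.\tag{5.1}$$
For small $\|\zeta\|$ define
$$\Psi(\zeta)=\frac12\sum_{i=1}^{2k}\sum_{l\ge1}(-1)^{l+1}\frac{(1+a_i)(1+a_{i+l})}{|x_{i+l}-x_i|^n},\qquad c_n=\sum_{l\ge1}\frac{(-1)^{l+1}}{l^n}>0.$$

**Lemma 5.1.** *Uniformly in $k$,*
$$\Psi(\zeta)-(p-2)c_n\sum_{i=1}^ka_i^2=kc_n+\tfrac12\langle Q\zeta,\zeta\rangle+O(\|\zeta\|^3),$$
*and the remainder has gradient $O(\|\zeta\|^2)$. The self-adjoint operator $Q$ and its inverse are uniformly bounded. If $\sum_1^kb_i=0$ and $b\in\mathcal X$ represents the functional $\zeta\mapsto\sum_1^kb_ia_i$, then $\langle Q^{-1}b,b\rangle\le-c\sum b_i^2$.*

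*Proof.* Each summand is $\pm l^{-n}$ times a fixed smooth function of $a_i$, $a_{i+l}$ and $(z_{i+l}-z_i)/l$. These three sequences have $\ell^2$ norm at most $\|\zeta\|$, which gives the remainder bounds. The linear terms sum to zero.

Put
$$T(\theta)=\sum_{l\ge1}(-1)^{l+1}l^{-n-2}(1-\cos l\theta).$$
Expand to second order and take the discrete Fourier transform. Up to a common positive factor, the quadratic part at frequency $\theta$ is $-nT(\theta)$ on $z^\perp$, and on $(a,z^\parallel)$ it is the Hermitian matrix
$$\begin{pmatrix}T''-(p-2)c_n&-\mathrm i\,nT'\\ \mathrm i\,nT'&n(n+1)T\end{pmatrix}.$$
The frequency $\theta=0$ does not contribute. The norm weights the Fourier coefficients of $z$ by $4\sin^2(\theta/2)$.

The Poisson kernel formula gives
$$T''(\theta)=\frac1{2(n-1)!}\int_0^\infty x^{n-1}\Big(1-\frac{\sinh x}{\cosh x+\cos\theta}\Big)dx.$$
So $T''$ is strictly decreasing on $[0,\pi]$. Since $T'(0)=T'(\pi)=0$, it follows that $T'>0$ on $(0,\pi)$, that $T''(\pi)<0$, and that $T\asymp\theta^2$ on $[0,\pi]$. Also $(T'^2-2TT'')'=-2TT'''\ge0$, so $T'^2\ge2TT''$.

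Consider the Schur complement
$$T''-(p-2)c_n-\frac{n}{n+1}\frac{T'^2}{T}.$$
Where $T''>0$, it is at most $-\frac{n-1}{n+1}T''$. Where $T''\le0$ it is negative, because $T'$ and $T''$ do not vanish together. Since $T''(0)>0$, it is at most $-c$ on $(0,\pi]$.

Thus the matrices are uniformly bounded and uniformly invertible in the weighted norm, and the $(a,a)$ entries of their inverses are at most $-c$. The multiplier commutes with the reflection defining $\mathcal X$, so these properties pass to the symmetric sequences. The $z^\perp$ part is decoupled and uniformly negative definite. ∎

### 5.2 Parameters and errors

We fix small constants $\alpha$, $\kappa$, $\kappa'$, in this order, and then let $k\to\infty$.

The pairs in $\mathcal K$ are critical for $L$, so their segments meet $\partial\Omega$ orthogonally. By Sard's theorem there are arbitrarily small $\kappa'$ for which the set $\{|L-L_0|\le\kappa'\}$ near $\mathcal K$ is a compact manifold with boundary, with $dL\neq0$ on its boundary. These sets shrink to $\mathcal K$.

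Let $\mathcal A$ be the manifold of triples $(y,y',O)$ with $(y,y')$ in this set, $O\in SO(N)$ and $O\iota=(y'-y)/L$. For $\|\zeta\|\lesssim\alpha$ put
$$\ell=L/k,\qquad\xi_i=y+\ell Ox_i,\qquad q_i=t(1+a_i),\qquad\sigma_i=(-1)^i.$$
Here $t$ ranges over the interval on which
$$s'(t)/t\in2c_n\gamma(k/L_0)^n\,[1-\kappa,1+\kappa].$$

The map from these parameters to $(q,\xi)$ is a submersion, because the line through $\xi_1$ and $\xi_k$ meets $\partial\Omega$ transversally at $y$ and $y'$. So it suffices to find a critical point in these parameters.

Put $\omega=\gamma t^2\ell^{-n}$ and $\mu=ts'(t)/\omega$. For small $\kappa'$ we have $\mu=2c_n+O(\kappa)$. Moreover, $2c_n-\mu$ is negative at the lower end of the $t$-interval and positive at the upper end, with size at least $c\kappa$.

By (5.1), $\rho(\xi_i)\gtrsim\ell d_i$ and $|\xi_i-\xi_j|\asymp\ell|i-j|$. Take $r=c/k$. Then $\omega\asymp\varepsilon^n$, and
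$$\delta\asymp k^{-2}\ (N=6),\qquad\delta\asymp k^{-3}\ (N=5),\qquad|\log\delta|\asymp k^2\ (N=4).$$
Take $\tau\asymp k^{-3/2}\log k$ if $N=6$, and $\tau\asymp k^{-1/2}\delta^mr^{-n}$ if $N=4,5$.

In the following bounds we suppress powers of $|\log\delta|$. Summing along the chain gives $w\lesssim\delta^mr^{-n}(1+\min_j|x-\xi_j|/r)^{1-n}$. Since $(n-1)2^*\ge N$,
$$|w|_{2^*}^{2^*}\lesssim k\varepsilon^N,\qquad\eta\lesssim k^{\frac{N+2}{2N}}\varepsilon^n+\tau^p.$$
Also $\int g|V|^{p-1}w^2$ is $O(k\varepsilon^2\omega)$ for $N=5,6$ and $O(k\varepsilon\omega)$ for $N=4$. Explicitly:

- For $N=6$: $\omega\asymp k^{-4}$, $|g|_\infty\lesssim k$, $\eta\lesssim k^{-3}$ and $|w|_{2^*}\lesssim k^{-5/3}$.
- For $N=5$: $\omega\asymp k^{-6}$, $|g|_\infty\lesssim k^2$, $\eta\lesssim k^{-14/3}$ and $|w|_{2^*}+\tau\lesssim k^{-2}$.
- For $N=4$: $\omega\gtrsim\delta^2$, and each error in Proposition 3.1(c) is at most $\delta^3$ times a power of $k$.

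Proposition 3.1 therefore applies. With the logarithms restored, it gives
$$|D(F-M)|\lesssim k^{-3/5}\omega\qquad(\text{with }\dot e=0\text{ if }N=6).\tag{5.2}$$

Write
$$M=\omega(\Psi_0+\Psi_h)+M_1-\sum s(q_i)-\sum\sigma_iq_ie(\xi_i),$$
where
$$\Psi_0=-\sum_{1\le i<j\le k}\sigma_i\sigma_j\frac{(1+a_i)(1+a_j)}{|x_i-x_j|^n},\qquad\Psi_h=\frac12\sum_{i,j=1}^k\sigma_i\sigma_j(1+a_i)(1+a_j)h(x_i,x_j),$$
and $h(x,x')=\gamma^{-1}\ell^nH(y+\ell Ox,y+\ell Ox')$. The term $M_1$ collects the pair interactions through $\Gamma_\lambda-\Gamma$. By (2.1),
$$|q_i\partial_{q_i}M_1|\lesssim\omega k^{-1}\log k,\qquad|\ell\nabla_{\xi_i}M_1|\lesssim\omega k^{-2}\log k.$$

Let $\mathbf n$ be a fixed smooth vector field on $\mathcal A$. A unit variation of $\zeta$ has $|v_i|\lesssim\sqrt k$, by (5.1), while $\mathbf n$ has $|v_i|\lesssim k$. Hence $F_1=F-M+M_1$ satisfies
$$\|\nabla_\zeta F_1\|=o(\omega),\qquad|t\partial_tF_1|+|\mathbf nF_1|=o(k\omega).\tag{5.3}$$

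### 5.3 The boundary term

The points $x_j$ with $j\notin[1,k]$ are the images of $x_1,\dots,x_k$ under repeated reflection in the walls $\{x\cdot\iota=0\}$ and $\{x\cdot\iota=k\}$. Thus $\Psi=\Psi_0+\Psi_{h_0}$, where $\gamma h_0$ is the regular part of the Green function of this slab.

By (G2) and the image series, both $h$ and $h_0$ satisfy
$$|h(x_i,x_j)|+d_i|\nabla_1h(x_i,x_j)|\lesssim(d_i+d_j+|i-j|)^{-n}.\tag{5.4}$$
In particular, $\Psi_h$ and $\Psi_{h_0}$ are $O(\log k)$. We claim that
$$\sup\|\nabla_\zeta(\Psi_h-\Psi_{h_0})\|\to0\quad\text{as }k\to\infty\text{ and }\kappa'\to0,\tag{5.5}$$
$$\mathbf n\Psi_h=o(k)\quad\text{for fixed }\kappa'.\tag{5.6}$$

By Hardy's inequality (5.1), the norm of a gradient is controlled by the $\ell^2$ norm in $i$ of $|\partial_{a_i}|+d_i|\nabla_{z_i}|$. By (5.4), these entries are $O(d_i^{1-n})$, which is square summable. Each entry is a sum over $j$ dominated by $(1+|i-j|)^{-n}$.

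It therefore suffices to consider indices $i,j$ within a bounded distance of the same end of the chain. There, by (G3), $h$ and $h_0$ have the same $C^1$ limit as $k\to\infty$ and the chord becomes orthogonal. This proves (5.5).

The terms of $k^{-1}\mathbf n\Psi_h$ are dominated by $(d_i^{-1}+d_j^{-1})(d_i+d_j+|i-j|)^{-n}$, whose sum has uniformly small tails. For bounded $i,j$, both $\mathbf n\xi_i$ and $\mathbf n\xi_j$ tend to $\mathbf ny$, which is tangent to $\partial\Omega$. The limit in (G3) is invariant under common tangential translations, so each such term tends to zero. The other end is treated in the same way. This proves (5.6).

### 5.4 Existence of a critical point

**The case $E=\{0\}$.** We have
$$\omega^{-1}ts'(q_i)=\mu\big(1+(p-2)a_i+O(a_i^2+k^{-2}|a_i|)\big).$$
The constant term does not contribute to $\nabla_\zeta$, because $\sum a_i=0$. Lemma 5.1, (5.3), (5.5) and (5.6) now give, for $\kappa$ and then $\kappa'$ small enough in terms of $\alpha$,
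$$\begin{aligned}\omega^{-1}\nabla_\zeta F&=Q\zeta+O(\alpha^2),\\ t\partial_tF&=k\omega\,(2c_n-\mu+o(1)),\\ \mathbf nF&=-k\omega\,(nc_n\,\mathbf nL/L+o(1)).\end{aligned}\tag{5.7}$$

Let $X$ be the product of $\mathcal A$, the $t$-interval, and the balls of radius $\alpha$ in the positive and negative spectral subspaces of $Q$. By (5.7), for small $\alpha$ the outward derivative of $F$ has a fixed strict sign on the boundary of each factor. All factors except $\mathcal A$ are balls. Lemma 4.1 applies to $F$ if $\mathcal K$ is a set of maxima of $L$, and to $-F$ if it is a set of minima.

**The case $N=6$, $E\ne\{0\}$.** Add the factor $\{e\in E:|e|_2\le k^{-3/2}\log k\}$. The term $\sum\sigma_iq_ie(\xi_i)$ has $\zeta$-gradient $O(\omega\tau\sqrt k)$, and its derivatives along $t\partial_t$ and $\mathbf n$ are $O(k\omega\tau)$. So (5.7) persists. Moreover,
$$|u-e|_2\lesssim|V|_2+|w|_2+\eta\lesssim k^{-3/2}.$$
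On the new face, therefore, $|u-e|_2=o(|e|_2)$, and
$$\partial_eF[e]=-\int|u|ue=-(1+o(1))\int|e|^3<0.$$
Lemma 4.1 applies again.

**The case $N=4,5$, $\lambda=\lambda_1$.** Let $e_1>0$ span $E$, and put $e=\vartheta k^{-1/2}(\omega/t)e_1$ with $|\vartheta|\le\alpha$. The new term in $M$ is $-\omega\vartheta\Xi$, where
$$\Xi=k^{-1/2}\sum(-1)^i(1+a_i)e_1(\xi_i).$$
Let $(b_i)$ be the sequence $(-1)^ik^{-1/2}e_1(y+\ell(i-\frac12)O\iota)$ minus its mean. Then $\sum b_i^2\asymp1$.

We have $\Xi=\langle b,\zeta\rangle+O(k^{-1/2})$ in $C^1$ with respect to $\zeta$. Indeed, for the terms containing $a_i$, use $\ell|z_i|\lesssim k^{-1/2}\|\zeta\|$ and $\sum|a_i|\le\sqrt k\|\zeta\|$. For the other terms, pair consecutive indices.

Substitute $\zeta=\zeta'+\vartheta Q^{-1}b$. Then
$$\tfrac12\langle Q\zeta,\zeta\rangle-\vartheta\langle b,\zeta\rangle=\tfrac12\langle Q\zeta',\zeta'\rangle-\tfrac12\vartheta^2\langle Q^{-1}b,b\rangle,$$
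and the coefficient of $\vartheta^2$ is at least $c>0$ by Lemma 5.1. The new term and the substitution change $t\partial_tF$ and $\mathbf nF$ by only $O(\sqrt k\,\omega)$. Lemma 4.1 applies with $\zeta'$ in place of $\zeta$ and with the extra factor $|\vartheta|\le\alpha$. ∎

## 6. Proof of Theorem 2

Let $N\in\{4,5\}$ and $\lambda>\lambda_1$. Put $\nu=p-1\in\{2,\frac43\}$ and $\hat E=\mathbb R\oplus E$. All signs $\sigma_i$ are now $+1$.

### 6.1 Equilibrium measures

Let $\mathcal P$ be the set of positive measures on $\Omega$ that have mass at most 1 and annihilate $E$. It is vaguely compact. By (G1), the functional
$$I(\mu)=-\iint G\,d\mu\,d\mu$$
is upper semicontinuous and bounded above on $\mathcal P$. Let $I_*$ be its maximum. A multiple of the first eigenfunction shows that $I_*>0$, because $\lambda>\lambda_1$. By homogeneity, maximizers have mass 1.

**Lemma 6.1.** *Maximizers are absolutely continuous. There are $\kappa_0,c_1>0$ such that, if $\mu\in\mathcal P$ and $I(\mu)\ge I_*-\kappa_0$, then $\int\psi^2d\mu\ge c_1|\psi|_\infty^2$ for all $\psi\in\hat E$.*

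*Proof.* Let $\Theta$ be the radial solution of $(\Delta+\lambda)\Theta=0$ with $\Theta(0)=1$. For small $h$ put $b_h=1_{B(0,h)}/\int_{B(0,h)}\Theta$. Then $\int b_h=1+O(h^2)$, and convolution with $b_h$ reproduces solutions of $(\Delta+\lambda)\psi=0$.

Hence $K_h=\Gamma_\lambda-b_h*\Gamma_\lambda$ vanishes for $|x|\ge h$. For $0<\varrho=|x|<h$ it satisfies
$$\big(\varrho^{N-1}\Theta^2(K_h/\Theta)'\big)'=\varrho^{N-1}\Theta b_h.$$
Integrating inward from $\varrho=h$ shows that $K_h\ge0$, and that $K_h\gtrsim h^{-n}$ for $|x|\le h/2$.

Let $\mu$ be a maximizer and let $\mu_1$ be its restriction to a compact set. The measure $\mu'=\mu-\mu_1+b_h*\mu_1$ annihilates $E$ and has mass $1+O(h^2)$. Since $\mathcal G(\mu-\mu')=K_h*\mu_1$ modulo $E$,
$$\int K_h*\mu_1\,d(\mu+\mu')=I(\mu')-I(\mu)\lesssim h^2.$$
Thus $(\mu_1\otimes\mu_1)\{|x-y|<h/2\}\lesssim h^N$. The mollifications of $\mu_1$ are therefore bounded in $L^2$, so $\mu_1\in L^2$.

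A nonzero $\psi\in\hat E$ is analytic, hence nonzero almost everywhere. So $\int\psi^2d\mu>0$ for every maximizer. The second assertion follows by compactness, since $\int\psi^2d\mu$ is vaguely lower semicontinuous. ∎

### 6.2 A discrete extremal problem

For $z=(a,\xi)\in(0,\infty)^k\times\Omega^k$, let $\mu_z$ be the measure with mass $a_i/k$ at $\xi_i$. Put
$$I_k=-k^{-2}\sum_{i\ne j}a_ia_jG(\xi_i,\xi_j),\qquad A=k^{-1}\sum a_i^\nu.$$
If $q_i=ta_iA^{-1/\nu}$ and $e=0$, then $M=\frac12k^2t^2\Phi(z)-ks(t)$, where
$$\Phi=A^{-2/\nu}I_k+k^{-2}\sum_i\Phi_1(a_iA^{-1/\nu},\xi_i).$$
Here $\Phi_1(a,x)=a^2H(x,x)$, with $2b_1a^2\log a$ added when $N=4$.

Let $d=k^{-1/n}$. Let $Z$ be the compact set of $z$ for which $\mu_z$ is a probability measure annihilating $E$ and
$$K^{-1}\le a_i\le K,\qquad|\xi_i-\xi_j|\ge d\ (j\ne i),\qquad\rho(\xi_i)\ge\rho_0,\tag{6.1}$$
$$\Phi(z)\ge I_*-\kappa.\tag{6.2}$$

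**Lemma 6.2.** *One can fix $\kappa<I_*/4$, $\rho_0$, $K$ and $c>0$ so that the following hold for large $k$.*

(i) *On $Z$ we have $\Phi\le I_*+o(1)$ and $k^{-2}\sum_{i\ne j}a_ia_j|G(\xi_i,\xi_j)|\le C$. Moreover, for $\psi\in\hat E$,*
$$k^{-1}\sum_{a_j\in[1/2,2]}a_j\psi(\xi_j)^2\ge\tfrac14c_1|\psi|_\infty^2.$$

(ii) *Some $z^0\in Z$ satisfies $\Phi(z^0)\ge I_*-\kappa/2$.*

(iii) *Suppose that $z\in Z$ gives equality somewhere in (6.1), at the index $i$. Then there is $z'\in Z$ with $\Phi(z')\ge\Phi(z)+c/k$. It is obtained by changing $(a_i,\xi_i)$ and multiplying the other $a_j$ by factors $1+O(1/k)$.*

*Proof.* In this proof, constants called $C$ are independent of $K$ and $\rho_0$. The $o$ and $O$ terms may depend on them.

(i) Take any sequence $z\in Z$ with $k\to\infty$, and pass to a limit $\mu_z\to\mu\in\mathcal P$. Truncating $G$ from above gives $\limsup I_k\le I(\mu)\le I_*$. By Jensen's inequality, $A\ge1$. Hence $\Phi\le I_*+o(1)$, $I(\mu)\ge I_*-\kappa$, and $A\le1+C\kappa$ for large $k$.

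For $a\notin[\frac12,2]$ we have $a^\nu-1-\nu(a-1)\ge a/C$. So the indices with $a_j\notin[\frac12,2]$ carry $\mu_z$-mass at most $C\kappa$. For small $\kappa$, now fixed, Lemma 6.1 gives the displayed inequality. The bound on the sum of $|G|$ follows from $G\ge-C$ and $I_k>0$.

(ii) Truncate the density of a maximizer so that it is bounded and compactly supported. Restore the constraints by a factor $1+\psi$ with small $\psi\in\hat E$. By dominated convergence, the resulting measure $\mu$ can be made to satisfy $I(\mu)>I_*-\kappa/4$.

Selecting grid points in small cubes gives sets of $k$ points, with separation $\gtrsim k^{-1/N}$, whose empirical measures converge to $\mu$. The separation makes the energy near the diagonal uniformly small, so $I_k\to I(\mu)$. Weights $a_i=1+\psi_k(\xi_i)$, with $\psi_k\to0$ in $\hat E$, restore the constraints. This proves (ii) for all small $\rho_0$.

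(iii) We move one point to the best available position, as in the classical separation argument for Fekete points. Put
$$v(x)=-k^{-1}\sum_{j\ne i}a_jG(x,\xi_j),\qquad\Lambda=I_k/A\in[1/C,C].$$
Let $v_j$ be the value at $\xi_j$ of this sum with its $j$-th term omitted. Let $\mathcal J=\{j\ne i:a_j\in[\frac12,2]\}$, and define
$$\langle\psi,\psi'\rangle=k^{-1}\sum_{j\in\mathcal J}a_j\psi(\xi_j)\psi'(\xi_j).$$
By (i) there is a unique $\psi_0=c_0+e_0\in\mathbb R\oplus E$, with $|\psi_0|_\infty\le C$, such that
$$\langle\psi_0,\psi\rangle=k^{-1}\sum_{j\in\mathcal J}a_j(v_j-\Lambda a_j^{\nu-1})\psi(\xi_j)\quad\text{for all }\psi\in\hat E.\tag{6.3}$$

Let $\bar v=\sup_\Omega(v-e_0)$. By (G1), $v-e_0\le C\rho$. For $j\ne i$, the function $v-e_0+k^{-1}a_jG(\cdot,\xi_j)$ has Laplacian at least $-C$. The maximum principle on $B(\xi_j,k^{-1/N})$ gives
$$v-e_0+k^{-1}a_jG(\cdot,\xi_j)\le\bar v+o(1)\quad\text{on }\overline B(\xi_j,d).\tag{6.4}$$
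In particular, $v_j-e_0(\xi_j)\le\bar v+o(1)$.

Average this over $j\ne i$ with weights $a_j/k$. Since $\mu_z$ annihilates $e_0$ and $k^{-1}\sum_{j\ne i}a_jv_j=I_k-2a_iv(\xi_i)/k$, we get $\bar v\ge I_k-o(1)\ge I_*/2$. Taking $\psi=1$ in (6.3) similarly gives $\bar v-c_0\ge\Lambda/2-o(1)$. Thus $1/C\le\bar v-c_0\le C$.

Fix $\rho_0$ so small that $C\rho_0\le I_*/4$. Fix $K\ge4$ so large that the maximizer $a'$ of $a\mapsto a(\bar v-c_0)-\Lambda a^\nu/\nu$ always lies in $[2/K,K/2]$.

Since $d^{-n}=k$, (6.4) shows that $v-e_0\le\bar v-c'$ within distance $d$ of any $\xi_j$ with $j\ne i$, for a constant $c'>0$. The same bound holds where $\rho\le\rho_0$. So $\bar v$ is attained at a point $x$ outside these regions. Put
$$\mathcal L(a,x)=a(v-\psi_0)(x)-\Lambda a^\nu/\nu.$$
Any equality in (6.1) at the index $i$ then implies $\mathcal L(a',x)-\mathcal L(a_i,\xi_i)\ge c''>0$.

Replace $(a_i,\xi_i)$ by $(a',x)$. For $j\in\mathcal J$, multiply $a_j$ by $1+\psi(\xi_j)/k$, where $\psi=O(1)$ in $\hat E$ is defined by
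$$\langle\psi,\psi'\rangle=a_i\psi'(\xi_i)-a'\psi'(x)\quad\text{for all }\psi'\in\hat E.$$
The new configuration $z'$ satisfies the linear constraints and (6.1).

Since $v(x)\ge-C$, we have $k^{-1}\sum_{j\ne i}a_j|G(x,\xi_j)|\le C$. So, up to $O(k^{-2})$,
$$I_k'-I_k=\frac2k\Big(a'v(x)-a_iv(\xi_i)+\frac1k\sum_{\mathcal J}a_jv_j\psi(\xi_j)\Big),\qquad A'-A=\frac1k\Big(a'^\nu-a_i^\nu+\frac\nu k\sum_{\mathcal J}a_j^\nu\psi(\xi_j)\Big).$$
The $\Phi_1$ term changes by $O(k^{-2})$. Using (6.3), we conclude that
$$\Phi(z')-\Phi(z)=\frac{2}{kA'^{2/\nu}}\big(\mathcal L(a',x)-\mathcal L(a_i,\xi_i)+O(1/k)\big)\ge\frac ck.\qquad∎$$

By (i), the equality constraints define a manifold near $Z$. At each point of the relative boundary $\partial Z$, equality holds somewhere in (6.1) or (6.2).

### 6.3 Coordinates and errors

For $z\in Z$ and $e',e''\in E$, with $e'$ small, put
$$\tilde a_i=a_i(1+e'(\xi_i)),\qquad q_i=t\tilde a_iA(\tilde a)^{-1/\nu},\qquad e=kte''.$$
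Fix a Euclidean structure on $E$, and let $\mathsf G_z$ be the Gram operator of $\mu_z$ on $E$. It is uniformly positive by Lemma 6.2(i).

The map $(t,e',e'',z)\mapsto(q,\xi,e)$ is a local diffeomorphism. Indeed, $e'$ is recovered from the equations $\sum q_i\psi(\xi_i)/(1+e'(\xi_i))=0$ for $\psi\in E$, whose Jacobian is negative definite. The other variables are then explicit.

Write $\Phi(\tilde a,\xi)-\Phi(z)=e'\cdot\Upsilon(e',z)$, where $\Upsilon$ is the average of the $e'$-gradient along the segment $[0,e']$. By Lemma 6.2(i), $\Upsilon$ is bounded in $C^1$ with respect to $e'$. Introduce $x_\pm\in E$ by
$$x_+-x_-=e',\qquad x_++x_-=\Upsilon-2A(\tilde a)^{-1/\nu}\mathsf G_ze''.$$
In these coordinates, exactly,
$$M=\tfrac12k^2t^2\big(\Phi(z)+|x_+|^2-|x_-|^2\big)-ks(t).\tag{6.5}$$

Let $X$ be defined by $s'(t)/(kt)\in[I_*/4,4I_*]$ and $|x_\pm|\le\alpha$, with $\alpha$ small. If $E=\{0\}$, the variables $x_\pm$ are absent. Put
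$$r=d^{9/8},\qquad\tau\asymp kt,\qquad\omega=kt^2,\qquad\mathcal B=\tfrac1{2^*}\int|Y|^{2^*}.$$
We will differentiate only in $(\log t,x_\pm)$, so $g\equiv1$.

If $N=4$, then $|\log\delta|\asymp k$. Proposition 3.1 applies, and $\mathcal B$ and all errors in (b) and (c) are at most $\delta^3$ times a power of $k$. They are therefore $O(\omega\exp(-ck))$.

If $N=5$, then $\delta\asymp k^{-1}$, $r=k^{-3/8}$, $\varepsilon\asymp k^{-5/8}$ and $\omega\asymp k^{-2}$. Consider
$$\hat w(x)=k^{-1}\sum_j(d^2+|x-\xi_j|^2)^{-3/2}.$$
By Lemma 6.2(i), its Dirichlet integral is at most $Ck^{-2}\sum_{i,j}(d+|\xi_i-\xi_j|)^{-3}\lesssim1$. Hence $|\hat w|_{10/3}\lesssim1$, and
$$\sum\hat w(\xi_i)\lesssim k,\qquad\sum\hat w(\xi_i)^{10/3}\lesssim d^{-5}=k^{5/3}.\tag{6.6}$$
It follows that $|w|_{2^*}\lesssim k^{-1/2}+(k\varepsilon^5)^{3/10}\lesssim k^{-1/2}$.

On $B_i$ we have $w\lesssim k^{-1/2}w_i$, where $w_i=\hat w(\xi_i)+k^{1/8}$. Interpolation in (6.6) gives $\sum w_i^2\lesssim k^{9/7}$ and $\sum w_i^{7/3}\lesssim k^{29/21}$. Therefore
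$$\int|V|^{p-1}w^2\lesssim\delta^2rk^{-1}\sum w_i^2\lesssim k^{-5/56}\omega,$$
$$\int|V|w^p\lesssim\delta^{3/2}r^2k^{-7/6}\sum w_i^{7/3}\lesssim k^{-1/28}\omega,$$
$$\eta\lesssim\delta^{3/2}k^{-1/2}k^{1/5}\Big(\sum w_i^2\Big)^{1/2}+k^{-7/6}\lesssim k^{-8/7}.$$
Proposition 3.1 applies and yields
$$F=k\beta+M-\mathcal B+o(\omega),\qquad\mathcal B\lesssim k^{1/3}\omega,\qquad|\nabla_{(\log t,x_\pm)}(F-M)|\lesssim k^{5/14}\omega.\tag{6.7}$$

### 6.4 Existence of a critical point

By (6.5), the outward derivative of $M$ on the boundary of each factor of $X$ has a fixed sign and size $\gtrsim k\omega$. All factors are balls, so $-F$ satisfies assumption 1 of Lemma 4.1. We now check assumption 2.

Let $t(z)$ solve $s'(t)=kt\Phi(z)$. Let $\omega(z)$ and $\mathcal B(z)$ be the values at $t=t(z)$, $x_\pm=0$. The value of $M$ there is a function $\mathfrak m$ of $\Phi(z)$, with $\mathfrak m'=k\omega(z)/2$. The quantity $\omega(z)$ decreases as $\Phi(z)$ increases. It changes by a bounded factor when $\Phi(z)$ changes by $O(1/k)$.

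We claim that every critical value of $F(\cdot,z)$ on $X$ equals
$$k\beta+\mathfrak m(\Phi(z))-\mathcal B(z)+o(\omega(z)).\tag{6.8}$$
For $N=5$, (6.5) and (6.7) confine the critical points to $|x_\pm|+|\log(t/t(z))|\lesssim k^{-9/14}$. In that region the gradient of $F$ is $O(k^{5/14}\omega)$, so $F$ varies by $O(k^{-2/7}\omega)$. For $N=4$ the corresponding region is exponentially small. This proves (6.8).

Let $z\in\partial Z$. Suppose first that equality holds in (6.2), and take $z'=z^0$. Then $\mathfrak m$ increases by at least $ck\omega(z)$ if $N=5$, and by at least $c\omega(z)$ if $N=4$. In both cases this dominates the other variable terms in (6.8).

Otherwise take $z'$ from Lemma 6.2(iii). Then $\mathfrak m$ increases by at least $c\omega(z)$. It remains to show that $\mathcal B(z')-\mathcal B(z)=o(\omega(z))$, which is clear for $N=4$.

For $N=5$, (6.6) gives $\hat w(\xi_i)\lesssim k^{1/2}$, both before and after the move. Hence $\Phi$, $A$, $\Upsilon(0,\cdot)$ and $\mathsf G_z$ change by $O(k^{-1/2})$. So the charges $q_j$, $j\ne i$, change by factors $1+O(k^{-1/2})$, and $e$ changes by $O(k^{-1})$.

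By (3.3), these changes alter $Y$ by $O(k^{-1})$ in $L^{2^*}$. The contribution of the moved bubble to $Y$ has $L^{2^*}$ norm $O(\varepsilon^{3/2})=O(k^{-15/16})$. Since $|Y|_{2^*}\lesssim k^{-1/2}$,
$$|\mathcal B(z')-\mathcal B(z)|\lesssim k^{-7/6-15/16}=o(k^{-2}).$$

Thus every critical value of $F(\cdot,z')$ exceeds every critical value of $F(\cdot,z)$. Lemma 4.1, applied to $-F$, gives a critical point of $F$. This proves Theorem 2 and completes the proof of Theorem 1. ∎
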